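# Screening Charges and the Fusion of Virasoro Sectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from the chiral algebra of the massless scalar field, we determine the fusion of the continuous series of sectors of the Virasoro net at every central charge $c>25$. The screening charges of the chiral boson are constructed as positive self-adjoint operators, and the Virasoro net is shown to be exactly their commutant in the chiral algebra. This allows us to assign an explicit localised morphism to each positive representation of $U_q(\mathfrak{sl}(2,\mathbb R))$. The result is a unitary braided tensor equivalence between direct integrals of positive representations and representations of the net with $L_0\ge(c-1)/24$, as predicted by Ponsot and Teschner. In particular, the Connes fusion of any two irreducible sectors in this range is the multiplicity-free direct integral of all of them.

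## 1 Introduction

Two-dimensional conformal field theories are usually studied by separating them into chiral halves. For globally hyperbolic spacetimes this was made precise by Crawford, Rejzner and Vicedo [CRV22], who built the chiral algebra of the massless scalar field on the space of null geodesics. They end by asking how two-dimensional theories may be assembled from chiral ones, and what can be obtained non-perturbatively.

In algebraic quantum field theory this assembly is governed by the sectors of the chiral algebra, together with their fusion and braiding [LR95]; see [Gui26] for theories which need not have a vacuum. The one chiral algebra that all models share is the Virasoro net, generated by the stress-energy tensor. Its sectors are understood for $c<1$ [KL04]. For $c>1$ every lowest weight $h\ge0$ labels a sector [BS90, Wei17], but to our knowledge no fusion product of two non-vacuum sectors has been computed.

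The fusion of a conformal net is normally found in one of two ways. One may solve the differential equations satisfied by four-point functions, as Wassermann did for loop groups [Was98]. Alternatively, one may compare with the tensor category of a vertex algebra, a method which now covers all strongly rational unitary theories [OAI26]. Neither is suited to our problem. For $c>1$ and $h>0$ the modules are irreducible Verma modules, so they give no differential equations and lie outside the category of [CJORY21]. Moreover, their product should be a direct integral.

There is nonetheless a precise prediction. Ponsot and Teschner [PT99] argued that for $c>25$ the modules with $h\ge(c-1)/24$ fuse as do the positive representations $\mathcal P_s$ of $U_q(\mathfrak{sl}(2,\mathbb R))$. This is a non-compact analogue of the Kazhdan–Lusztig equivalence, and we prove it in operator-algebraic form. Write $\mathcal H_h$ for the irreducible module of lowest weight $h$.

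**Theorem 1.1.** *Let $c=1+6(b+b^{-1})^2$ and $q=e^{i\pi b^2}$, with $0<b<1$. The representations of the Virasoro net in which $L_0\ge(c-1)/24$ are closed under Connes fusion. They form a braided tensor category (without unit) which is unitarily equivalent to the category of direct integrals of the $\mathcal P_s$, $s\ge0$. The equivalence takes $\mathcal P_s$ to $\mathcal H_{(c-1)/24+s^2}$. In particular, for all $h_1,h_2\ge(c-1)/24$,*
$$\mathcal H_{h_1}\boxtimes\mathcal H_{h_2}\;\cong\;\int_{[(c-1)/24,\,\infty)}^{\oplus}\mathcal H_h\,dh,$$
*and the associator is given by the Racah–Wigner coefficients of* [PT01].

We shall not compute any conformal block. We attach to each interval the screening charge $\int_I{:}e^{2b\varphi}{:}$ of the chiral boson (Section 2), and show that the Virasoro net is the part of the chiral algebra which commutes with it (Section 3). A quantum group module can then be inserted as a point defect. Once suitably dressed, the defect conserves the screening charge, and so defines a morphism of the Virasoro net (Section 4). Section 5 identifies the resulting sectors.

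Several of the ideas have precursors. The positivity of screening charges, their Weyl relations, and the use of the quantum dilogarithm to add them appear at a formal level in Teschner's lecture [Tes03]. The kernel property is classical for vertex algebras [FF96]; we need it for von Neumann algebras. Ordered exponentials of screening currents were related to the universal $R$-matrix in [BLZ99]. The discrete dynamics of Section 5.1 is Kashaev's Dehn twist [Kas01], which also governs the Liouville zero modes [FV08]. On the quantum group side we rely on [PT01, BT03], as stated in Theorem 4.3.

## 2 Chiral Observables

Throughout, $0<b<1$, $Q=b+b^{-1}$ and $c=1+6Q^2$, so that $(c-1)/24=Q^2/4$. An *interval* is an open interval of $\mathbb R$ of length at most $2\pi$. Those shorter than $2\pi$ are also regarded as subsets of $S^1=\mathbb R/2\pi\mathbb Z$. We say that $I_1$ is *to the left of* $I_2$ if it precedes $I_2$ and both lie in one interval. Hilbert spaces are separable.

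### 2.1 Sectors of the Virasoro Net

Let $\mathrm{Diff}$ be the group of increasing diffeomorphisms of $\mathbb R$ which commute with translation by $2\pi$. Supports are understood modulo $2\pi$, and we suppress the central extension from the notation. The algebra $\mathfrak V(I)$ is generated, in the vacuum representation $\pi_0$ on $\mathcal H_0$, by the diffeomorphisms supported in $I$. The net $\mathfrak V$ is additive and has the Reeh–Schlieder property and Haag duality.

A representation of $\mathfrak V$ is a compatible family of normal representations of the $\mathfrak V(I)$. It carries a positive energy representation of $\mathrm{Diff}$, obtained by multiplying local diffeomorphisms. Irreducible representations are of the form $\mathcal H_h$, and general ones are direct integrals of these [DFK04, Car04, Wei06].

A *morphism localised in $I_0$*, with multiplicity space $M$, is a compatible family of normal unital homomorphisms
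$$\rho:\mathfrak V(J)\to\mathfrak V(J)\otimes B(M),\qquad J\Supset I_0,$$
such that $\rho(x)=x\otimes1$ whenever $x$ is localised in an interval disjoint from $I_0$. It turns any representation $\pi$ into a representation $\pi\circ\rho$. As the local algebras are of type III, these morphisms are equivalent to DHR endomorphisms. We recall their theory [FRS92, Gui21].

- Intertwiners from $\pi_0\circ\rho$ to $\pi_0\circ\rho'$ lie in $\mathfrak V(I_0)\otimes B(M,M')$.
- The product $\rho\boxtimes\rho':=(\rho\otimes\mathrm{id})\rho'$ represents Connes fusion. If $X$ is an intertwiner with source $\rho$, then $X\boxtimes X'=X\,(\rho\otimes\mathrm{id})(X')$.
- The braiding is $\varepsilon(\rho,\rho')=t^*(\rho\otimes\mathrm{id})(t)$, where $t$ is any unitary intertwiner from $\rho'$ to a morphism localised to the right of $I_0$.
- (*Balancing.*) For irreducible $\rho,\rho'$, the operator $e^{2\pi iL_0}$ on $\rho\boxtimes\rho'$ is a scalar multiple of $(\varepsilon(\rho',\rho)\varepsilon(\rho,\rho'))^{\pm1}$. The sign is a matter of orientation and will play no role.

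### 2.2 The Chiral Boson

Let $\mathcal F$ be the Fock space of oscillators $a_n$, $n\ge1$, with vacuum $\Omega$ and energy $\Lambda=\sum na_n^*a_n$. On $\mathcal K=L^2(\mathbb R)\otimes\mathcal F$, with zero modes $[\mathsf x,p]=i/2$, put
$$\varphi(u)=\mathsf x+pu+\sum_{n\ge1}(2n)^{-1/2}\big(a_ne^{-inu}+a_n^*e^{inu}\big).$$
Then $[\varphi(u),\varphi(u')]=-\frac{i\pi}2\operatorname{sgn}(u-u')$ for $|u-u'|<2\pi$. Up to normalisation, $\partial\varphi$ is the chiral boson of [CRV22]. Translations are generated by $L_0=p^2+\Lambda+Q^2/4$.

A *shift* is a smooth real function $\lambda$ with periodic derivative. It is implemented by a Weyl operator, $W_\lambda^*\varphi W_\lambda=\varphi+\lambda$, and these operators act irreducibly. Let $\mathfrak F(I)$ be the von Neumann algebra generated by the $e^{i\varphi(g)}$ with real $g\in C_c^\infty(I)$.

Put $\alpha_t=\operatorname{Ad}e^{2\pi itp}$, which sends $\varphi$ to $\varphi+\pi t$. We say that $X$ has *charge* $\sigma$ if $\alpha_t(X)=e^{2\pi i\sigma t}X$. Let $\mathfrak A(I)$ be the charge zero part of $\mathfrak F(I)$. If $I_1$ is to the left of $I_2$ and $X_j\in\mathfrak F(I_j)$, then
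$$X_1X_2=\alpha_{-\sigma}(X_2)X_1\ \text{ if $X_1$ has charge $\sigma$},\qquad X_2X_1=\alpha_\sigma(X_1)X_2\ \text{ if $X_2$ has charge $\sigma$}.\tag{2.1}$$
Indeed, when the charged operator is a Weyl operator, this holds on generators of the other algebra, hence on all of it. This special case gives (2.1) for any charged operator against Weyl generators, and hence in general.

We shall use the following standard facts [Ara63, BS90].

**(B1)** The algebra $\mathfrak A(I)$ is generated by the $e^{i\varphi(g)}$ with $\int g=0$. If $|I|<2\pi$, each fibre map $X\mapsto X(p)\in B(\mathcal F)$ is a faithful normal representation of it, and $X(p)=(W_{pu}^*XW_{pu})(0)$. Also $\bigcap_{\delta>0}\mathfrak F((u,u+\delta))=\mathbb C$, since functions vanishing near a point are dense in $H^{1/2}$.

**(B2)** There is a representation $U$ of $\mathrm{Diff}$ on $\mathcal K$, commuting with $p$, such that
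$$U(\gamma)\varphi(u)U(\gamma)^*=\varphi(\gamma u)+\tfrac Q2\log\gamma'(u).$$
It comes from a representation $\int^\oplus\pi_p\,dp$ of $\mathfrak V$, by which we regard $\mathfrak V(I)$ as a subalgebra of $\mathfrak A(I)$. The fibre $\pi_p$ acts on $\mathcal F$, depends strongly continuously on $p$, and is equivalent to $\mathcal H_{Q^2/4+p^2}$.

**(B3)** Put $\xi=\tan(u/2)$ and $\lambda_0=\frac Q2\log(1+\xi^2)$. For $X\in\mathfrak A(I)$ with $I\Subset(-\pi,\pi)$, let $\varpi(X)=(W_{\lambda_0}^*XW_{\lambda_0})(0)$, where $\lambda_0$ is cut off away from $I$. In the coordinate $\xi$ this is the vacuum representation of the chiral boson on the line, with stress-energy tensor $T={:}(\partial\varphi)^2{:}-Q\partial^2\varphi$. The subspace which $\mathfrak V$ generates from $\Omega$ is $\mathcal H_0$.

### 2.3 The Quantum Dilogarithm

Faddeev's function is defined for $|\operatorname{Im}z|<Q/2$ by
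$$\Phi(z)=\exp\int_{\mathbb R+i0}\frac{e^{-2izw}\,dw}{4w\sinh(bw)\sinh(w/b)}.$$
It satisfies $\overline{\Phi(z)}=\Phi(\bar z)^{-1}$ and
$$\Phi(z-\tfrac{ib}2)=(1+e^{2\pi bz})\Phi(z+\tfrac{ib}2),\qquad\Phi(z)\Phi(-z)=\Phi(0)^2e^{i\pi z^2}.$$
It tends to $1$ as $\operatorname{Re}z\to-\infty$, uniformly on closed substrips.

For self-adjoint operators we write $a\prec y$ if $[a,y]=i/2\pi$ in Weyl form, that is, $e^{2\pi ita}ye^{-2\pi ita}=y-t$. In this case the pentagon identity holds [FKV01]:
$$\Phi(y)\Phi(a)=\Phi(a)\Phi(a+y)\Phi(y).$$
We define $a\boxplus a'$ by letting $e^{2\pi b(a\boxplus a')}$ be the form sum of $e^{2\pi ba}$ and $e^{2\pi ba'}$. Whenever the sums are densely defined, $\boxplus$ is commutative and associative.

**Lemma 2.1.**

1. *If $a\prec y$ then $\Phi(y)\,a\,\Phi(y)^*=a\boxplus(a+y)$. If $y\prec a$ then $\Phi(y)^*a\,\Phi(y)=a\boxplus(a+y)$. In both cases $\|e^{\pi b(a+y)}\psi\|=\|e^{\pi by}e^{\pi ba}\psi\|$ on the form domain of the sum.*
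2. *If $a\prec a'$ and $t\in\mathbb R$, then $\Phi(a\boxplus a'+t)=\Phi(a+t)\Phi(a'+t)$.*

*Proof.* For $a\prec y$ we may take $y$ to be multiplication and $a=\frac i{2\pi}\frac d{dy}$. By the Paley–Wiener theorem, $\psi$ lies in the domain of $e^{\pi ba}$ if and only if it extends holomorphically to $0<\operatorname{Im}y<b/2$ with bounded $L^2$ norms on horizontal lines. Then $e^{\pi ba}\psi=\psi(\cdot+ib/2)$. Since $a+y=e^{i\pi y^2}ae^{-i\pi y^2}$, the domain of $e^{\pi b(a+y)}$ has the same description, with the weight $e^{2\pi ry}$ on the line of height $r$.

Now $|\Phi(y+ir)|^{-2}$ is comparable to $1+e^{4\pi ry}$ uniformly for $0\le r\le b/2$, and equals it at $r=b/2$. Hence $\Phi^{-1}\psi$ is in the domain of $e^{\pi ba}$ exactly when $\psi$ is in both domains, and the forms agree. The case $y\prec a$ follows by complex conjugation.

For (2), put $y=a'-a$. Then $\Phi(a\boxplus a'+t)=\Phi(y)\Phi(a+t)\Phi(y)^*$, and we apply the pentagon identity. ∎

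### 2.4 Screening Charges

Formally, the vertex operator is $\mathsf V(u)={:}e^{2b\varphi(u)}{:}=\mathsf B(u)^*\mathsf B(u)$, where
$$\mathsf B(u)=e^{b(\mathsf x+pu)}\otimes A(u),\qquad A(u)=\exp\Big(2b\sum_{n\ge1}(2n)^{-1/2}a_ne^{-inu}\Big).$$
Let $\mathcal G$ be the span of the vectors $G\otimes W_\lambda\Omega$, where $G\in L^2(\mathbb R)$ is the exponential of a complex quadratic polynomial and $\lambda$ is periodic with mean zero. It is invariant under shifts and translations. On it, $\mathsf B(u)$ is defined and
$$e^{itL_0}\mathsf B(u)e^{-itL_0}=\mathsf B(u+t),\qquad\mathsf B(u)W_\lambda=c_\lambda(u)W_\lambda\mathsf B(u),\tag{2.2}$$
where $c_\lambda$ is smooth and $|c_\lambda|^2=e^{2b\lambda}$.

A *test section* over $I$ is a finite sum of functions $\zeta(u)=g(u)G(u)\otimes W_\lambda\Omega$, where $g\in C_c^\infty(I)$ and the coefficients of the Gaussian $G(u)$ are smooth in $u$. We have $A(u)^*\Omega=\sum_{n\ge0}e^{inu}\omega_n$, where $\omega_n$ has energy $n$ and $\sum\|\omega_n\|^2t^n=(1-t)^{-2b^2}$. So $\|\omega_n\|$ grows polynomially. By (2.2),
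$$\mathsf B^\dagger\zeta:=\int\mathsf B(u)^*\zeta(u)\,du$$
is therefore given by a norm convergent series.

Let $\mathsf B_I:\mathcal K\to L^2(I,\mathcal K)$ be the adjoint of $\mathsf B^\dagger$, restricted to test sections over $I$. It is closed and extends $\psi\mapsto\mathsf B(\cdot)\psi$ on $\mathcal G$.

**Definition 2.2.** The *screening charge* of $I$ is $\mathsf S(I)=\mathsf B_I^*\mathsf B_I$. Its form is $\mathfrak s_I(\psi)=\|\mathsf B_I\psi\|^2$, set equal to $\infty$ off the domain.

The form $\mathfrak s_I$ is lower semicontinuous, and it is the supremum of the $\mathfrak s_{I'}$ with $I'\Subset I$. Both relations (2.2) pass to $\mathsf B_I$ by duality. Thus $\ker\mathsf S(I)$ is invariant under all shifts, and so is trivial. We may therefore write
$$\mathsf S(I)=e^{2\pi bz_I}.$$
Constant shifts give $\alpha_t(z_I)=z_I+t$, that is, $z_I\prec p$. As $I$ shrinks to a point, $\mathfrak s_I\to0$ on $\mathcal G$, so $\Phi(z_I+t)\to1$ strongly.

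**Proposition 2.3.**

1. *If $I$ is cut at a point into $I_1$ and $I_2$, then $z_I=z_{I_1}\boxplus z_{I_2}$.*
2. *For $\gamma\in\mathrm{Diff}$, we have $U(\gamma)z_IU(\gamma)^*=z_{\gamma I}$.*
3. *The operator $z_I$ is affiliated with $\mathfrak F(I)$. Consequently $z_{I_1}\prec z_{I_2}$ whenever $I_1$ is to the left of $I_2$.*

*Proof.* (1) Let $\psi$ be in both form domains, and let $F\in L^2(I,\mathcal K)$ combine $\mathsf B_{I_1}\psi$ and $\mathsf B_{I_2}\psi$. Fix $\zeta(u)=G(u)\otimes W_\lambda\Omega$. The distribution
$$g\mapsto\langle\psi,\mathsf B^\dagger(g\zeta)\rangle-\int g\,\langle F,\zeta\rangle\,du$$
is supported at the cut. Evaluate it on $ge^{iru}$, with $g=1$ near the cut. The result is a polynomial in $r$, times a phase.

As $r\to+\infty$ the first term tends to zero, because $A(u)^*\Omega$ contains only frequencies $n\ge0$. The second tends to zero by the Riemann–Lebesgue lemma. So the polynomial vanishes, and $\mathsf B_I\psi=F$. The converse is restriction.

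For (2) and (3) we need two approximation statements.

*(a) If $I'\Subset I$ and $\psi\in\mathcal K$, there are $\psi_j\in\mathcal G$ with $\psi_j\to\psi$ and $\limsup\mathfrak s_{I'}(\psi_j)\le\mathfrak s_I(\psi)$.*

Jensen's inequality applies to the lower semicontinuous seminorm $\mathfrak s_{I'}^{1/2}$. For small $t$ we have $\mathfrak s_{I'}(e^{itL_0}\psi)\le\mathfrak s_I(\psi)$. Average $e^{itL_0}\psi$ against a narrow, non-negative Gevrey bump whose Fourier transform is $O(\exp(-\delta|E|^{2/3}))$. Next average over the affine shifts $W_\lambda$ with a narrow Gaussian weight. This multiplies the vector by a constant times $e^{-\delta'(\mathsf x^2+p^2)}$, and by (2.2) it increases the form by a factor arbitrarily close to $1$. We obtain the required approximants within the ranges of the operators
$$N_\delta=e^{-\delta(\mathsf x^2+p^2)}\otimes e^{-\delta\Lambda^{2/3}},\qquad\delta>0.$$
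At energy $n$ there are at most $n$ particles, in the first $n$ modes. The norm of $A(u)$ there is thus at most $\exp\sqrt{2b^2n(1+\log n)}$. Hence $\mathsf B(u)N_\delta$ is bounded, uniformly for $u\in I$. Finally, $N_\delta^{-1}$ maps the coherent vectors with finitely many excited modes onto a total set. Their span therefore approximates the range of $N_\delta$ in form norm, which proves (a).

*(b) Let $j_{\epsilon,u}$ be an even, compactly supported mollifier of width $\epsilon$ centred at $u$. Put*
$$\mathsf V_\epsilon(u)=e^{2b\varphi(j_{\epsilon,u})-2b^2\mathrm{var}(j_{\epsilon,u})},\qquad\mathrm{var}(g)=-\tfrac12\iint g(u)g(u')\log\big|2\sin\tfrac{u-u'}2\big|\,du\,du'.$$
*Then $\mathfrak s_I(\psi)\le\liminf_{\epsilon\to0}\int_I\|\mathsf V_\epsilon(u)^{1/2}\psi\|^2du$ for every $\psi$.*

Define $\mathsf B_\epsilon$ with the mollified field. Then $\|\mathsf B_\epsilon(u)\psi\|=\|\mathsf V_\epsilon(u)^{1/2}\psi\|$ on $\mathcal G$. This space is a core for $\mathsf V_\epsilon(u)^{1/2}$, being invariant under $e^{it\varphi(j_{\epsilon,u})}$. So for every $\psi$ and every test section $\zeta$,
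$$|\langle\psi,\mathsf B_\epsilon^\dagger\zeta\rangle|^2\le\|\zeta\|_{L^2}^2\int_I\|\mathsf V_\epsilon(u)^{1/2}\psi\|^2du.$$
Since $\mathsf B_\epsilon^\dagger\zeta\to\mathsf B^\dagger\zeta$ by dominated convergence in the defining series, (b) follows.

Now let $Z=U(\gamma)$, or let $Z$ be a unitary in $\mathfrak F(I)'$ and $\gamma=\mathrm{id}$. Put $\kappa=\gamma^{-1}$ and take $I'\Subset I$. For $u\in\gamma I'$ and small $\epsilon$, the operator $Z^*\mathsf V_\epsilon(u)Z$ is the normally ordered exponential of $2b\varphi(\kappa_*j_{\epsilon,u})$, multiplied by
$$\exp\Big(2b^2\big(\mathrm{var}(\kappa_*j_{\epsilon,u})-\mathrm{var}(j_{\epsilon,u})\big)+bQ\int j_{\epsilon,u}\log\kappa'\Big).$$
This factor converges uniformly to $\kappa'(u)^{bQ-b^2}=\kappa'(u)$. By (b), $\mathfrak s_{\gamma I'}(Z\psi)\le\mathfrak s_{I'}(\psi)$ for $\psi\in\mathcal G$.

By (a) and semicontinuity, $\mathfrak s_{\gamma I'}(Z\psi)\le\mathfrak s_I(\psi)$ for all $\psi$. Taking the supremum over $I'$, and repeating the argument for $Z^*$, gives $\mathfrak s_{\gamma I}(Z\psi)=\mathfrak s_I(\psi)$. This proves (2) and the affiliation. The last claim follows from (2.1), since $e^{2\pi i\sigma z_I}$ has charge $\sigma$. ∎

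## 3 The Virasoro Net as a Kernel

By Proposition 2.3(2), $\mathfrak V(I)$ commutes with $z_I$. We shall now prove the converse.

**Theorem 3.1.** *If $|I|<2\pi$, then $\mathfrak V(I)=\mathfrak F(I)\cap\{p,z_I\}'$.*

Write $\mathfrak B(I)$ for the right-hand side. Its elements have charge zero, so they commute with the screening charges of intervals to the left or right of $I$. By additivity, $\mathfrak B(I)\subset\mathfrak B(J)$ for $I\subset J$. The family $\mathfrak B$ is also covariant under $\mathrm{Diff}$, so we may assume that $I\Subset(-\pi,\pi)$.

The *symbol* of $X\in\mathfrak A(I)$ is
$$\sigma_X(\lambda)=\langle\Omega,\varpi(W_\lambda^*XW_\lambda)\Omega\rangle.$$
It depends only on $\lambda|_I$ modulo constants. Written as a normalised matrix element between coherent vectors, it extends to an entire function on $C^1(\bar I,\mathbb C)$, and it determines $X$. We regard $\lambda$ as a function of $\xi$.

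**Lemma 3.2.** *If $X\in\mathfrak B(I)$ and $\lambda$ is holomorphic near $\bar I$, then for a contour around $\bar I$,*
$$\oint e^{2b\lambda(\xi)}\,\sigma_X\big(\lambda-b\log(\xi-\cdot)\big)\,d\xi=0.\tag{3.1}$$

*Proof.* Take $J\Supset I$ and $g\in C_c^\infty(J)$ equal to $1$ near $\bar I$. Let $\psi\in\mathcal G$. As $X$ commutes with $\mathsf S(J)$, both $X\psi$ and $X^*\psi$ are in its form domain. The function
$$\langle\mathsf B_J\psi,\mathsf B_JX\psi\rangle(u)-\langle\mathsf B_JX^*\psi,\mathsf B_J\psi\rangle(u)$$
integrates to zero over $I$, and over each subinterval of $J\setminus\bar I$. It therefore integrates to zero against $g$. In terms of $\mathsf V(g)\psi=\mathsf B^\dagger(g\,\mathsf B\psi)$, this says that
$$\langle\mathsf V(g)\psi,X\psi\rangle=\langle X^*\psi,\mathsf V(g)\psi\rangle.\tag{3.2}$$

Choose $\psi=W_\lambda(G_\delta\otimes\Omega)$. Here $\lambda$ is a real trigonometric polynomial, and $G_\delta$ is the real centred Gaussian in which $p$ has variance $\delta$. The two-point function in $G_\delta\otimes\Omega$ is
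$$\mathrm{const}+\delta uu'-\tfrac12\log\big(2i\sin\tfrac{u-u'-i0}2\big).$$
Let $\sigma^\delta(\lambda)$ be the expectation of $W_\lambda^*XW_\lambda$ in $G_\delta\otimes\Omega$. By (B1), it is the Gaussian average over $p$ of $\sigma_X(\lambda-\lambda_0+pu)$. Consider
$$\Xi(u)=e^{2b\lambda(u)+2b^2\delta u^2}\,\sigma^\delta\Big(\lambda+2b\delta u\,(\cdot)-b\log\sin\tfrac{u-\cdot}2\Big),$$
which is holomorphic near $J$, away from $\bar I$.

Up to a common constant, $\langle\mathsf V(\bar u)\psi,X\psi\rangle=\Xi(u)$ for $\operatorname{Im}u<0$, and $\langle X^*\psi,\mathsf V(u)\psi\rangle=\Xi(u)$ for $\operatorname{Im}u>0$. For Weyl operators $X$ this is Wick's formula, and it extends because both sides are normal functionals of $X$. So (3.2) equates the two boundary values of $\Xi$, tested against $g$. Hence $\oint\Xi\,du=0$.

Let $\delta\to0$, and extend to all $\lambda$ holomorphic near $\bar I$ by analyticity and Runge's theorem. Modulo terms constant in $u'$,
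$$\log\sin\tfrac{u-u'}2=\log(\xi-\xi')-\tfrac12\log(1+\xi'^2).$$
Replace $\lambda$ by $\lambda+\frac{Q-b}2\log(1+\xi^2)$. Since $b(Q-b)=1$ and $(1+\xi^2)du=2d\xi$, we obtain (3.1). ∎

*Proof of Theorem 3.1.* Let $X\in\mathfrak B(I)$, and let $\Pi$ be the projection of $\mathcal F$ onto the subspace $\mathcal H_0$ of (B3).

*Step 1: the vacuum state is Möbius invariant on $\mathfrak B$.* Apply (3.1) to $\lambda=-b^{-1}\log(w-\cdot)$, with $w\notin\bar I$. Outside $\bar I$ the integrand has only a double pole at $w$, and it is $O(\xi^{-2})$ at infinity. Its residue at $w$ is
$$\frac bQ\,\partial_w\,\sigma_X\big(-Q\log(w-\cdot)\big).$$
So $\sigma_X(-Q\log(w-\cdot))$ is independent of $w$, and equal to $\sigma_X(0)$.

Let $m$ be a real, orientation-preserving Möbius transformation of $\xi$ whose pole $w$ lies outside $\bar I$. Put $X^m=U(\gamma)XU(\gamma)^*$, where $\gamma$ agrees with $m$ near $\bar I$. The covariance of the boson is Möbius invariant, and $\frac Q2\log m'=-Q\log|w-\cdot|$ up to a constant. Therefore
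$$\langle\Omega,\varpi(X^m)\Omega\rangle=\sigma_X(\tfrac Q2\log m')=\langle\Omega,\varpi(X)\Omega\rangle.$$

*Step 2: $x:=\Pi\varpi(X)\Pi$ belongs to $\mathfrak V(I)$.* Apply Step 1 to $y_1Xy_2$, with $y_1,y_2\in\mathfrak V(I)$. By the Reeh–Schlieder property, $\Pi\varpi(X^m)\Pi$ is the transform of $x$ under $m$ in the vacuum representation of $\mathfrak V$.

Let $I_1\subset S^1$ be an interval whose closure is disjoint from $\bar I$. Choose the pole of $m$ in a gap between the two. Then $mI$ and $mI_1$ are disjoint bounded intervals of the line, so $\Pi\varpi(X^m)\Pi$ commutes with $\mathfrak V(mI_1)$. Thus $x$ commutes with $\mathfrak V(I_1)$, and Haag duality gives $x\in\mathfrak V(I)$.

*Step 3: $X=x$.* Replacing $X$ by $X-x$, we may assume that $\Pi\varpi(X)\Omega=0$. We must show that $X=0$.

For $\lambda$ holomorphic on a disc about $0$ which contains $\bar I$, expand
$$\sigma_X(\lambda(r\,\cdot))=\sum_{n\ge0}r^n\sigma_n(\lambda),\qquad|r|\le1.$$
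Each $\sigma_n$ is a polynomial of weight $n$ in $\lambda'(0),\lambda''(0),\dots$, that is, a vector of weight $n$ in the Heisenberg vertex algebra. Rescaling (3.1) on a large circle shows that each $\sigma_n$ is annihilated by the algebraic screening operator
$$\sigma\longmapsto\operatorname{Res}_\xi\,e^{2b\lambda(\xi)}\sigma\big(\lambda-b\log(\xi-\cdot)\big).$$

This operator is a map of Virasoro modules into the Fock module of lowest weight $1$ [FF96]. It sends $\lambda'(0)$ to a non-zero lowest weight vector, and it annihilates the submodule generated by the vacuum. For $c>1$, the Verma module of weight $1$ and the universal vacuum module are irreducible. In weight $n$ they have dimensions $\mathsf p(n-1)$ and $\mathsf p(n)-\mathsf p(n-1)$, where $\mathsf p$ counts partitions. The Heisenberg algebra has dimension $\mathsf p(n)$. So the kernel is exactly the Virasoro vacuum module, and every $\sigma_n$ lies in it.

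For distinct $w_1,\dots,w_k$ in the upper half-plane, the vector $T(w_1)\cdots T(w_k)\Omega$ lies in $\mathcal H_0$, and is thus orthogonal to $\varpi(X)\Omega$. It has finitely many particles. Its inner product with $\varpi(X)\Omega$ is therefore a finite combination of derivatives of $\sigma_X$ at $0$, in the directions $(\bar w_j-\cdot)^{-1}$ and $(\bar w_j-\cdot)^{-2}$. For large $|w_j|$ this gives
$$0=\sum_n\big\langle T(\bar w_1)\cdots T(\bar w_k)\,\sigma_n(0)\big\rangle,$$
in terms of vertex algebra correlators. The $n$-th term is homogeneous of degree $-2k-n$, so each term vanishes. As the vacuum module is irreducible, $\sigma_n=0$ for all $n$. Polynomials are dense in $C^1(\bar I)$, so $\sigma_X=0$ and $X=0$. ∎

## 4 Sectors from the Quantum Group

### 4.1 Positive Representations

We describe modules by the logarithms of their generators.

**Definition 4.1.** For $s\ge0$, the *positive representation* $\mathcal P_s$ is $L^2(\mathbb R)$, with an irreducible pair $\mathsf k\prec\mathsf f$ and with
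$$\mathsf e=Z_s(-\mathsf f-\mathsf k)Z_s^*,\qquad Z_s=\Phi(\mathsf k+s)\Phi(\mathsf k-s).$$
A *module* is a direct integral of such representations, with arbitrary multiplicities. A morphism of modules is a bounded operator intertwining $\mathsf k$, $\mathsf e$ and $\mathsf f$.

We have $\mathsf e\prec\mathsf k\prec\mathsf f$, and two applications of Lemma 2.1(1) give
$$\mathsf e=(-\mathsf f-\mathsf k)\boxplus(-\mathsf f-s)\boxplus(-\mathsf f+s)\boxplus(-\mathsf f+\mathsf k).\tag{4.1}$$
The $\mathcal P_s$ are irreducible, and by (4.1) they are pairwise inequivalent.

**Lemma 4.2.** *In any module, and for any real $t$,*
$$\Phi(t+\mathsf f)\,\big((t-\mathsf k)\boxplus\mathsf e\big)\,\Phi(t+\mathsf f)^*=\mathsf e\boxplus(t+\mathsf k).$$

*Proof.* Insert (4.1), and use Lemma 2.1(1) with $y=t+\mathsf f$. Conjugation by $\Phi(y)$ takes $(-\mathsf f-\mathsf k)\boxplus(t-\mathsf k)$ to $-\mathsf f-\mathsf k$. It takes $-\mathsf f+\mathsf k$ to $(-\mathsf f+\mathsf k)\boxplus(t+\mathsf k)$, and it fixes $-\mathsf f\pm s$. ∎

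Marking the second factor by primes, we equip $M\otimes M'$ with the generators
$$\mathsf k+\mathsf k',\qquad(\mathsf e-\mathsf k')\boxplus\mathsf e',\qquad\mathsf f\boxplus(\mathsf f'+\mathsf k).\tag{4.2}$$
This product is strictly associative. Put
$$\Gamma=e^{2\pi i\mathsf k\mathsf k'},\qquad R=\Gamma^*\,\Phi(\mathsf e+\mathsf f').$$
The usual generators of $U_q(\mathfrak{sl}(2,\mathbb R))$ are $K=e^{-\pi b\mathsf k}$ and
$$E=\frac{e^{2\pi b(\mathsf e+\mathsf k/2)}}{2\sin\pi b^2},\qquad F=\frac{e^{2\pi b(\mathsf f-\mathsf k/2)}}{2\sin\pi b^2}.$$
In these terms (4.2) reads $\Delta(E)=E\otimes K+K^{-1}\otimes E$, and likewise for $F$, while $R$ is Faddeev's universal $R$-matrix. We quote the following result; see also [Kas01, NT13].

**Theorem 4.3** (Ponsot–Teschner [PT01], Bytsko–Teschner [BT03]). *For all $s_1,s_2\ge0$ there is a unitary equivalence of modules*
$$\mathcal P_{s_1}\otimes\mathcal P_{s_2}\cong\int_{[0,\infty)}^\oplus\mathcal P_s\,ds.$$
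*The operator $R$, followed by the flip, is a braiding. The monodromy $R_{21}R$ acts on the component $\mathcal P_s$ as $e^{\pm2\pi is^2}$, with a fixed sign, times a constant depending only on $s_1$ and $s_2$.*

### 4.2 Defects and Localised Morphisms

Fix a short interval $I_0=(u_1,u_2)$, and write $z=z_{I_0}$. For $J=(u_0,u_3)\Supset I_0$ with $|J|<2\pi$, let $z_-$ and $z_+$ belong to $(u_0,u_1)$ and $(u_2,u_3)$. Given a module $M$, we extend our notation by writing $\alpha_{\mathsf k}=\operatorname{Ad}e^{2\pi i\mathsf kp}$. Define
$$\Theta_M:\mathfrak F(J)\to\mathfrak F(J)\otimes B(M),\qquad\Theta_M(X)=\Phi(z_-+\mathsf f)^*\,\alpha_{\mathsf k}(X)\,\Phi(z_-+\mathsf f).$$
One may think of $M$ as a point defect at $u_1$, which $\Phi(z_-+\mathsf f)$ moves to the left end of $J$.

Suppose that $X$ is localised to the right of $u_1$. Then $e^{2\pi it(z_-+\mathsf f)}$ acts on $X$ by $\alpha_{-t}$, according to (2.1), and it sends $\mathsf k$ to $\mathsf k+t$. It therefore commutes with $\alpha_{\mathsf k}(X)$, and
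$$\Theta_M(X)=\alpha_{\mathsf k}(X),\qquad X\in\mathfrak F((u_1,u_3)).\tag{4.3}$$

**Definition 4.4.** A *dressing* of $M$ in $I_0$ is a unitary $D\in\mathfrak F(I_0)\otimes B(M)$ such that
$$DpD^*=p+\mathsf k,\qquad DzD^*=\mathsf e\boxplus(z+\mathsf k).$$

Dressings exist. Cut $I_0$ into $I_1$ and $I_2$, and put $y=z_{I_2}-z_{I_1}$. Then $y$ commutes with $p$. Also $z\prec y$, because $z=\Phi(y)z_{I_1}\Phi(y)^*$. By Lemma 2.1(1) we may take
$$D=\Phi(\mathsf e-z-\mathsf k)^*\,e^{-2\pi i\mathsf kz}\,e^{2\pi i\mathsf ky}.\tag{4.4}$$
For $M=\mathcal P_s$ this depends strongly continuously on $s$.

Any dressing is the product of $e^{-2\pi i\mathsf kz}$ and an operator of charge zero. Using (2.1), it follows that
$$\alpha_t(D)=e^{-2\pi it\mathsf k}D,\qquad\operatorname{Ad}D=\begin{cases}\alpha_{-\mathsf k}&\text{on fields to the left of }I_0,\\ \alpha_{\mathsf k}&\text{on fields to the right of }I_0.\end{cases}\tag{4.5}$$

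**Proposition 4.5.** *For a dressed module $(M,D)$, the formula*
$$\rho_{M,D}(x)=D^*\,\Theta_M(x)\,D,\qquad x\in\mathfrak V(J),$$
*defines a morphism of $\mathfrak V$ localised in $I_0$.*

*Proof.* Note that $\alpha_{\mathsf k}(x)=x$. The operator $\Phi(z_-+\mathsf f)$ commutes with $p+\mathsf k$, so $\rho_{M,D}(x)$ commutes with $p$.

Next, $z_J=z_-\boxplus z\boxplus z_+$, and (4.5) gives
$$Dz_JD^*=(z_--\mathsf k)\boxplus\mathsf e\boxplus(z+\mathsf k)\boxplus(z_++\mathsf k).$$
Conjugate by $\Phi(z_-+\mathsf f)$. The last two terms are fixed, and Lemma 4.2 applies to the first two with $t=z_-$. The result is $\mathsf e\boxplus(z_J+\mathsf k)$, which commutes with $x\otimes1$. Hence $\rho_{M,D}(x)$ commutes with $z_J$. Applying Theorem 3.1 to its matrix elements in $M$, we find that $\rho_{M,D}(x)\in\mathfrak V(J)\otimes B(M)$.

If $J$ is enlarged to the left by an interval $I'$, Lemma 2.1(2) multiplies $\Phi(z_-+\mathsf f)$ on the left by $\Phi(z_{I'}+\mathsf f)$. This factor commutes with $x$, so the maps are compatible. Finally, if $x$ is localised in $(u_0,u_1)$ or in $(u_2,u_3)$, then it commutes with both $z_-$ and $D$. In that case $\rho_{M,D}(x)=x\otimes1$. ∎

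**Proposition 4.6.** *The map $\tau\mapsto D'^*\tau D$ is a bijection from the module morphisms $M\to M'$ onto the intertwiners $\rho_{M,D}\to\rho_{M',D'}$.*

*Proof.* If $\tau$ is a morphism, then $D'^*\tau D$ commutes with $p$ and $z$. By Theorem 3.1 it lies in $\mathfrak V(I_0)\otimes B(M,M')$, and it is clearly an intertwiner.

Conversely, let $X$ be an intertwiner and put $Y=D'XD^*$. Then $Y\in\mathfrak F(I_0)\otimes B(M,M')$, and $Y\Theta_M(x)=\Theta_{M'}(x)Y$ for $x\in\mathfrak V(J)$. By (4.3), $Y$ commutes with $U(\gamma)$ for every $\gamma$ supported in $(u_1,u_3)$. Such diffeomorphisms shrink $I_0$ to $(u_1,u_1+\delta)$ for any $\delta>0$. By (B1), $Y=1\otimes\tau$ for some $\tau\in B(M,M')$.

Since $X$ commutes with $p$, the operator $\tau$ intertwines $\mathsf k$. Since $X$ commutes with $z$, it intertwines
$$\mathsf e\boxplus(t+\mathsf k)=\Phi(t+\mathsf k-\mathsf e)\,\mathsf e\,\Phi(t+\mathsf k-\mathsf e)^*$$
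for all real $t$. Letting $t\to-\infty$ shows that it intertwines $\mathsf e$.

Lastly, $\Phi(z_-+\mathsf f')\,\tau\,\Phi(z_-+\mathsf f)^*$ commutes with $\mathfrak V(J)$. Conjugating by diffeomorphisms supported in $J$, we see that it is unchanged when $(u_0,u_1)$ is replaced by $(u_0,u_0+\delta)$. Letting $\delta\to0$ shows that it equals $\tau$. Thus $\tau$ intertwines $\Phi(t+\mathsf f)$ for all $t$. These functions of $\mathsf f$ separate points, so $\tau$ intertwines $\mathsf f$. ∎

### 4.3 Fusion and Braiding

**Proposition 4.7.** *Let $(M,D)$ and $(M',D')$ be dressed modules. Then $\Gamma^*D'D$ is a dressing of $M\otimes M'$, and*
$$\rho_{M,D}\boxtimes\rho_{M',D'}=\rho_{M\otimes M',\,\Gamma^*D'D}.$$
*The bijection of Proposition 4.6 preserves tensor products of morphisms, and takes the braiding $R$ to the braiding $\varepsilon$.*

*Proof.* Conjugation by $D'D$ takes $p$ to $p+\mathsf k+\mathsf k'$, and takes $z$ to $\mathsf e\boxplus(\mathsf e'+\mathsf k)\boxplus(z+\mathsf k+\mathsf k')$. Conjugation by $\Gamma^*$ sends $\mathsf e$ to $\mathsf e-\mathsf k'$ and $\mathsf e'$ to $\mathsf e'-\mathsf k$. By (4.2), $\Gamma^*D'D$ is a dressing.

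Since $\mathsf f'+\mathsf k\prec\mathsf f$, Lemma 2.1(2) gives
$$\Phi(z_-+\mathsf f'+\mathsf k)\,\Phi(z_-+\mathsf f)=\Phi\big(z_-+\mathsf f\boxplus(\mathsf f'+\mathsf k)\big).$$
This says that $(\Theta_M\otimes\mathrm{id})\Theta_{M'}=\Theta_{M\otimes M'}$. By (4.3) and (4.5), $(\Theta_M\otimes\mathrm{id})(D')=\Gamma^*D'$. The formula for the product follows.

Let $\tau:(M,D)\to(M_1,D_1)$ and $\tau':(M',D')\to(M_1',D_1')$ be module morphisms. The same identities give
$$(D_1^*\tau D)\boxtimes(D_1'^*\tau'D')=D_1^*\,\tau\,\alpha_{\mathsf k}(D_1')^*\,\tau'\,\alpha_{\mathsf k}(D')\,D.$$
As $\tau$ intertwines $\mathsf k$, the right-hand side is the image of $\tau\otimes\tau'$.

For the braiding, let $\tilde I_0$ be a short interval with left endpoint $u_2$, and let $\tilde D$ be a dressing of $M'$ in $\tilde I_0$. Put
$$t=\tilde D^*\,\Phi(z+\mathsf f')^*\,D'.$$
By Lemma 2.1(2), $t$ intertwines $\rho_{M',D'}$ with the morphism $\rho_{M',\tilde D}$ localised in $\tilde I_0$. It commutes with $p$. It also commutes with $z\boxplus z_{\tilde I_0}$, since its three factors act successively by
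$$z\boxplus z_{\tilde I_0}\ \mapsto\ \mathsf e'\boxplus(z+\mathsf k')\boxplus(z_{\tilde I_0}+\mathsf k')\ \mapsto\ (z-\mathsf k')\boxplus\mathsf e'\boxplus(z_{\tilde I_0}+\mathsf k')\ \mapsto\ z\boxplus z_{\tilde I_0}.$$
By Theorem 3.1, $t$ is an intertwiner in the Virasoro net. It has charge zero and is localised to the right of $u_1$, so (4.3) gives $\varepsilon=t^*D^*tD$.

The corresponding map $M\otimes M'\to M'\otimes M$ is, with the flip suppressed,
$$(\Gamma^*DD')\,\varepsilon\,(\Gamma^*D'D)^*=\Gamma^*D\,\Phi(z+\mathsf f')\,\tilde DD^*\tilde D^*\,\Phi(z+\mathsf f')^*\,\Gamma.$$
By (4.5), $\tilde DD^*\tilde D^*=\alpha_{-\mathsf k'}(D)^*=D^*\Gamma^*$. Moreover $\Gamma^*\mathsf f'\Gamma=\mathsf f'+\mathsf k$. The expression thus becomes
$$\Gamma^*\,\Phi\big(\mathsf e\boxplus(z+\mathsf k)+\mathsf f'\big)\,\Phi(z+\mathsf k+\mathsf f')^*=\Gamma^*\,\Phi(\mathsf e+\mathsf f')=R,$$
where we used Lemma 2.1(2) with $\mathsf e\prec z+\mathsf k$. ∎

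Dressed modules form a tensor category which is equivalent to that of modules. We have therefore obtained a fully faithful, unitary, braided tensor functor into the representations of $\mathfrak V$. It remains to find its image.

## 5 Identification of the Sectors

Let $\rho_s$ be the morphism of $\mathcal P_s$ with the dressing (4.4). By Proposition 4.6 the $\rho_s$ are irreducible and pairwise inequivalent. Hence
$$\pi_0\circ\rho_s\cong\mathcal H_{h(s)}$$
for an injective, measurable function $h\ge0$.

### 5.1 Fusion with the Fock Representations

**Proposition 5.1.** *For each $s$ and almost every $p$, the spectrum of $L_0$ in $\pi_p\circ\rho_s$ is $[Q^2/4,\infty)$.*

*Proof.* Take $u_1=0$. Conjugate the representation $\int^\oplus\pi_p\circ\rho_s\,dp$ on $\mathcal K\otimes\mathcal P_s$ by $e^{-2\pi i\mathsf fp}D$. This takes $p$ to $\mathsf k$. It takes the representation to $\pi^\sharp\otimes1$, where $\pi^\sharp$ acts on $\mathcal K$ by
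$$\pi^\sharp(x)=\Phi(z_-)^*x\,\Phi(z_-)\quad\text{for }x\in\mathfrak V(J),\qquad\pi^\sharp(x)=x\quad\text{for $x$ localised away from }I_0.$$
So $\pi_p\circ\rho_s\cong\pi^\sharp$ for almost every $p$, and it suffices to study $\pi^\sharp$.

By Lemma 2.1(2) there are unitaries $C(u,u')$, for $u,u'\in\mathbb R$, such that $C(u,u')C(u',u'')=C(u,u'')$ and $C(u,u')=\Phi(z_{(u,u')})$ for $0<u'-u\le2\pi$. By Proposition 2.3(2), $\gamma\mapsto C(0,\gamma0)U(\gamma)$ is a representation. It agrees with $\pi^\sharp$ on local diffeomorphisms, and hence everywhere. The rotations of $\pi^\sharp$ are thus
$$U^\sharp(t)=\Phi(z_{(0,t)})\,e^{itL_0},\qquad0<t\le2\pi,\tag{5.1}$$
where $L_0$ is the free generator, whose spectrum is $[Q^2/4,\infty)$.

As $r\to\infty$, the unitarily equivalent groups $\alpha_{-r}(U^\sharp(t))$ converge strongly to $e^{itL_0}$. So the spectrum of $\pi^\sharp$ contains $[Q^2/4,\infty)$.

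For the other inclusion, write $\hat z=z_{(0,2\pi)}$. Up to a phase, $U^\sharp(2\pi)$ equals $\Phi(\hat z)e^{2\pi ip^2}$. Put $\psi_n=U^\sharp(2\pi n)\psi$. We claim that for every $\psi$ and $r$,
$$1_{\hat z>-r}\,\psi_n\to0\qquad(n\to\infty).\tag{5.2}$$
To see this, set
$$\mu_n^\pm=\|e^{\pm\pi bp}\psi_n\|^2,\qquad\nu_n=\|e^{\pi b(\hat z-p)}\psi_n\|^2.$$
It is enough to treat the dense set of $\psi$ for which these are finite at $n=0$. We have $-p\prec\hat z\prec p$ and $e^{-2\pi ip^2}\hat ze^{2\pi ip^2}=\hat z-2p$. The two cases of Lemma 2.1(1) therefore give
$$\mu^+_{n+1}=\mu^+_n+\nu_n,\qquad\mu^-_n=\mu^-_{n+1}+\nu_{n+1}.$$
It follows that $\sum\nu_n<\infty$ and that the $\mu_n^\pm$ are bounded.

Since $\nu_n=\|e^{\pi b\hat z}e^{-\pi bp}\psi_n\|^2$, the bounded sequence $e^{-\pi bp}\psi_n$ satisfies (5.2). For $\chi\in C_c^\infty(\mathbb R)$, the operator $\chi(p)e^{\pi bp}$ is convolution in $\hat z$ with a Schwartz function. Hence $\chi(p)\psi_n$ also satisfies (5.2). The bounds on $\mu_n^\pm$ allow us to make $(1-\chi(p))\psi_n$ uniformly small, which proves the claim.

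For $0<t\le2\pi$ we have $\mathsf S((0,t))\le\mathsf S((0,2\pi))$. As $x/(1+x)$ is operator monotone, (5.2) also holds with $z_{(0,t)}$ in place of $\hat z$. Applying it to the vector $U^\sharp(t)\psi$ and using (5.1), we get
$$\|U^\sharp(t)\psi_n-e^{itL_0}\psi_n\|\to0.$$
This holds for every $\psi$, so it extends to all $t>0$ by iteration. Consequently
$$\langle\psi,U^\sharp(t)\psi\rangle=\lim_{n\to\infty}\langle\psi_n,e^{itL_0}\psi_n\rangle.$$
By Lévy's continuity theorem, every spectral measure of $U^\sharp$ is a weak limit of measures on $[Q^2/4,\infty)$, and so is supported there. ∎

### 5.2 The Lowest Weights

**Lemma 5.2.** *If $s_j\to s$ and $h(s_j)\ge Q^2/4$ for all $j$, then $h(s_j)\to h(s)$.*

*Proof.* The dressing is strongly continuous in $s$, so $\rho_{s_j}(x)\to\rho_s(x)$ strongly for each local $x$. The associated representations $U_j$ of $\mathrm{Diff}$ therefore converge strongly, element by element, to that of $\rho_s$. In particular, their rotation generators converge in the strong resolvent sense.

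Their spectra are $h(s_j)+\mathbb N$. The lowest weight unit vector $v$ of $\rho_s$ is thus a limit of unit eigenvectors $v_j$, with eigenvalues $h(s_j)+n_j\to h(s)$. Pass to any subsequence along which $n_j=n$ is constant. Then $h(s_j)=Q^2/4+p_j^2$ with $p_j\to p_*\ge0$.

Identify the $j$-th representation with $\pi_{p_j}$ on $\mathcal F$. The $v_j$ become unit vectors in the finite-dimensional space $\{\Lambda=n\}$, so we may assume that they converge there to some $v_*$. By (B2), the matrix coefficients of $v_*$ in $\pi_{p_*}$ are the limits of $\langle v_j,U_j(\gamma)v_j\rangle$. They therefore equal those of $v$. Both representations are irreducible, so they are equivalent, and $h(s)=Q^2/4+p_*^2=\lim h(s_j)$. ∎

**Theorem 5.3.** *For every $s\ge0$, we have $h(s)=Q^2/4+s^2$.*

*Proof.* The construction of Section 4 commutes with direct integrals. By Theorem 4.3 and Proposition 4.7, for all $s_1,s_2$,
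$$\pi_0\circ(\rho_{s_1}\boxtimes\rho_{s_2})\cong\int_{[0,\infty)}^\oplus\mathcal H_{h(s)}\,ds,\tag{5.3}$$
and the monodromy acts on the fibre at $s$ as a constant times $e^{\pm2\pi is^2}$. By balancing, there are a sign and a constant $\beta$ such that
$$h(s)\equiv\beta\pm s^2\pmod1\qquad\text{for almost every }s.\tag{5.4}$$

For almost every $s$, the numbers $h(\sqrt{s^2+j})$, $j\in\mathbb N$, are then congruent modulo $1$. They are also distinct and non-negative, so they are unbounded. Hence $\{s:h(s)>Q^2/4\}$ has positive measure. By (5.4), the preimage of a null set under $h$ is null. We can therefore choose $s_1$ with $h(s_1)=Q^2/4+p^2$, where $p$ is not exceptional for Proposition 5.1 applied to $\rho_0$.

For this $s_1$ and for $s_2=0$, the left-hand side of (5.3) is equivalent to $\pi_p\circ\rho_0$. Proposition 5.1 now gives
$$\operatorname{ess\,inf}h=Q^2/4.\tag{5.5}$$

Let $\Sigma$ be the set of full measure on which (5.4) holds and $h\ge Q^2/4$. By Lemma 5.2, every value $h(s)$ is the limit of $h$ at $s$ along the dense set $\Sigma$. So $h$ is continuous, and (5.4) holds everywhere. It follows that $h(s)\mp s^2$ is constant. Since $h\ge0$, we must have $h(s)=h(0)+s^2$, and (5.5) gives $h(0)=Q^2/4$. ∎

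*Proof of Theorem 1.1.* By Propositions 4.5–4.7, the assignment $(M,D)\mapsto\pi_0\circ\rho_{M,D}$ is a fully faithful, unitary, braided tensor functor. By Theorem 5.3 it takes $\mathcal P_s$ to $\mathcal H_{Q^2/4+s^2}$.

The representations with $L_0\ge Q^2/4$ are exactly the direct integrals of the $\mathcal H_h$ with $h\ge Q^2/4$. As the functor commutes with direct integrals, these form its essential image. The fusion rule is (5.3), because the measures $ds$ and $dh$ are equivalent. Finally, a tensor equivalence identifies the two associators, and that of the $\mathcal P_s$ is computed in [PT01]. ∎

## Conclusions and Outlook

We have seen that the chiral algebra of the massless scalar field determines the fusion and braiding of the Virasoro sectors with $c>25$ and $h\ge(c-1)/24$. This supplies, for a continuous family of sectors, the data from which two-dimensional theories are assembled out of chiral ones. It is natural to ask next whether a Longo–Rehren construction over this family reproduces the Liouville theory of [GKRV24].

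Two ranges remain open. The first is $0<h<(c-1)/24$. Definition 4.1 still makes sense for imaginary $s$ with $|s|<Q/2$, and we expect it to give these sectors, but we have not identified them. The second is $1<c\le25$. For $c<25$ the parameter $b$ is not real, so the screening charges are no longer positive and Section 2.4 would need to be replaced. It would also be interesting to extend Theorem 3.1 to several screening charges, as this would open the same route to $W$-algebras.

## References

[Ara63] H. Araki, *A lattice of von Neumann algebras associated with the quantum theory of a free Bose field*, J. Math. Phys. 4 (1963).

[BLZ99] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Integrable structure of conformal field theory III. The Yang–Baxter relation*, Commun. Math. Phys. 200 (1999).

[BS90] D. Buchholz, H. Schulz-Mirbach, *Haag duality in conformal quantum field theory*, Rev. Math. Phys. 2 (1990).

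[BT03] A. Bytsko, J. Teschner, *R-operator, co-product and Haar-measure for the modular double of $U_q(\mathfrak{sl}(2,\mathbb R))$*, Commun. Math. Phys. 240 (2003).

[Car04] S. Carpi, *On the representation theory of Virasoro nets*, Commun. Math. Phys. 244 (2004).

[CJORY21] T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout, J. Yang, *Tensor categories arising from the Virasoro algebra*, Adv. Math. 380 (2021).

[CRV22] S. Crawford, K. Rejzner, B. Vicedo, *Chirality in 2d pAQFT*, arXiv:2205.01003.

[DFK04] C. D'Antoni, K. Fredenhagen, S. Köster, *Implementation of conformal covariance by diffeomorphism symmetry*, Lett. Math. Phys. 67 (2004).

[FF96] B. Feigin, E. Frenkel, *Integrals of motion and quantum groups*, Lecture Notes in Math. 1620, Springer (1996).

[FKV01] L. Faddeev, R. Kashaev, A. Volkov, *Strongly coupled quantum discrete Liouville theory I*, Commun. Math. Phys. 219 (2001).

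[FRS92] K. Fredenhagen, K.-H. Rehren, B. Schroer, *Superselection sectors with braid group statistics and exchange algebras II*, Rev. Math. Phys., special issue (1992).

[FV08] L. Faddeev, A. Volkov, *Discrete evolution for the zero-modes of the quantum Liouville model*, arXiv:0803.0230.

[GKRV24] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Conformal bootstrap in Liouville theory*, Acta Math. 233 (2024).

[Gui21] B. Gui, *Categorical extensions of conformal nets*, Commun. Math. Phys. 383 (2021).

[Gui26] B. Gui, *Minkowskian open/closed conformal field theory possibly without vacuum: the Cardy case*, arXiv:2606.30928.

[Kas01] R. Kashaev, *The quantum dilogarithm and Dehn twists in quantum Teichmüller theory*, in Integrable Structures of Exactly Solvable Two-Dimensional Models of Quantum Field Theory, Kluwer (2001).

[KL04] Y. Kawahigashi, R. Longo, *Classification of local conformal nets. Case $c<1$*, Ann. of Math. 160 (2004).

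[LR95] R. Longo, K.-H. Rehren, *Nets of subfactors*, Rev. Math. Phys. 7 (1995).

[NT13] I. Nidaiev, J. Teschner, *On the relation between the modular double of $U_q(\mathfrak{sl}(2,\mathbb R))$ and the quantum Teichmüller theory*, arXiv:1302.3454.

[OAI26] OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint (2026), github.com/openai/math.

[PT99] B. Ponsot, J. Teschner, *Liouville bootstrap via harmonic analysis on a noncompact quantum group*, arXiv:hep-th/9911110.

[PT01] B. Ponsot, J. Teschner, *Clebsch–Gordan and Racah–Wigner coefficients for a continuous series of representations of $U_q(\mathfrak{sl}(2,\mathbb R))$*, Commun. Math. Phys. 224 (2001).

[Tes03] J. Teschner, *A lecture on the Liouville vertex operators*, arXiv:hep-th/0303150.

[Was98] A. Wassermann, *Operator algebras and conformal field theory III*, Invent. Math. 133 (1998).

[Wei06] M. Weiner, *Conformal covariance and positivity of energy in charged sectors*, Commun. Math. Phys. 265 (2006).

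[Wei17] M. Weiner, *Local equivalence of representations of $\mathrm{Diff}^+(S^1)$ corresponding to different highest weights*, Commun. Math. Phys. 352 (2017).
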